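# Semiparametric Efficiency Bounds for Dyadic Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how precisely a parameter can be estimated from data on all pairs of $N$ agents when dependence between pairs sharing an agent is unrestricted. For conditional moment restrictions, including linear, logit and gravity regressions, we find the exact local asymptotic minimax risk and an estimator that attains it. This is the dyadic counterpart of Chamberlain's (1987) theorem. In networks without agent covariates, the lower bound extends to every semiparametric model for the distribution of a dyad. It equals the infimum of the dyadic-robust variance over the model's i.i.d. influence functions. The bound can be zero even though the usual estimators converge only at rate $\sqrt N$. For conditioning variables with a bounded conditional density, we then find the optimal rate at each sufficiently smooth distribution. Every power of $N$ between $\sqrt N$ and $N$ occurs, and one confidence interval adapts to all of them.

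**JEL Classification:** C13, C14, C21.

**Keywords:** Networks, Dyads, Semiparametric Efficiency, Optimal Instruments

## 1 Introduction

Trade flows, risk-sharing links and other outcomes defined for pairs of agents are usually analyzed by pooling the pairs. The researcher fits a regression by least squares or Poisson pseudo-likelihood (Santos Silva and Tenreyro, 2006), and then corrects the standard errors for dependence between pairs that share an agent (Fafchamps and Gubert, 2007). For independent observations, Chamberlain (1987) showed how much precision such estimators give up and how to recover it. This paper answers the same questions for dyadic data.

The limit distributions of pooled estimators are now well understood (Tabord-Meehan, 2019; Graham, 2020; Davezies, D'Haultfœuille and Guyonvarch, 2021; Menzel, 2021). Recent work makes inference robust to an unknown convergence rate (Harrison and Jacho-Chávez, 2026; Hounyo, Lin, Song and Wang, 2026). Results on optimality concern rates. Graham, Niu and Powell (2019) showed that a dyadic kernel density estimator converges at rate $\sqrt N$. Minimax rates for regression functions and densities followed in Graham, Niu and Powell (2021) and Cattaneo, Feng and Underwood (2024). Sbai Sassi (2024) gives a rate-optimal estimator for linear regression with interactive agent effects. We know of no earlier efficiency bound for dyadic regression with unrestricted dependence.

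We obtain three results.

1. **The bound.** The efficient variance is the infimum of the dyadic-robust variance over all influence functions of the corresponding i.i.d. problem. We prove the lower bound for arbitrary semiparametric models without agent covariates, and for conditional moment restrictions with arbitrary agent covariates. The instruments that are optimal for i.i.d. data are generally not optimal here.
2. **Attainment.** Under conditional moment restrictions, an explicit estimator attains the bound. It requires no model for the dependence and no smoothness in the covariates.
3. **Faster rates.** When the bound is zero, the estimator converges faster than $\sqrt N$. Under density and smoothness conditions, we determine the shortest possible length of a valid confidence interval at each distribution, up to constants, and attain it.

The main difficulty is the lower bound. The natural way to perturb a network is to reweight its agents. Reweighting by $N^{-1/2}$ changes the distribution of a dyad by a linear term, which can be made to respect the model, and a quadratic term of order $N^{-1}$, which generally does not. With order $N^2$ dyads, a correction of that size applied dyad by dyad is detectable. Section 3 gives an example in which no argument based on contiguous alternatives can deliver the bound. We instead assign the whole correction to a small fraction of *balancing agents*. They restore the model exactly while carrying almost no information.

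Section 2 sets out the model and estimator. Section 3 states the bounds, Section 4 gives the distribution theory, and Section 5 treats faster rates. Section 6 works through two examples, and Section 7 discusses extensions. Proofs are in Appendix A.

We write $|\cdot|$ for the Euclidean or Frobenius norm, $|\cdot|_{\rm op}$ for the operator norm, and $\|\cdot\|$ for the $L^2$ norm. The space $L_0^2$ consists of square-integrable functions with mean zero. The variable $\xi$ is standard normal, and $C$ is a constant that may change from line to line.

## 2 Model and estimator

#### Model

For agents $i=1,\dots,N$ and the $n=\binom N2$ dyads among them, we observe
$$X_i=X(A_i),\qquad W_{ij}=W(A_i,A_j,V_{ij})=W(A_j,A_i,V_{ij}).\tag{1}$$
The latent attributes $A_i$ are i.i.d. with law $\nu$. The shocks $V_{ij}=V_{ji}$ are i.i.d. and independent of the attributes. All variables take values in standard Borel spaces, and $W_{ij}$ includes the unordered pair $\{X_i,X_j\}$. The covariate $X_i$ may be absent.

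We call the law $P$ of the observed network a network generating process (NGP), and write $F$ for the law of $W_{12}$. By Aldous (1981) and Hoover (1979), (1) amounts to exchangeability together with independence of subnetworks on disjoint sets of agents.

The average of $\psi(W_{ij})$ over all dyads, centered and multiplied by $\sqrt N$, has limiting variance
$$\Omega(\psi)=4\,\mathbb V\big(\mathbb E[\psi(W_{12})\mid A_1]\big)=4\,\mathbb C\big(\psi(W_{12}),\psi(W_{13})\big).\tag{2}$$
This is the dyadic-robust variance.

Our models restrict only $F$. The leading case is
$$\mathbb E[\rho(W_{12},\theta)\mid Z_{12}]=0,\tag{3}$$
where $Z_{12}$ is a known function of $W_{12}$ and $\rho$ takes values in $\mathbb R^q$. The target is $\beta=c'\theta$ for a given $c\ne0$. We often omit the subscript $12$, and write $\rho$ for the residual at the true parameter.

The parameter space $\Theta$ is a compact convex subset of Euclidean space, and $\rho(w,\cdot)$ is twice continuously differentiable. Let $\bar\rho(w)$ be the largest norm over $\Theta$ of $\rho(w,\cdot)$ and its first two derivatives. Fix a known bounded instrument matrix $p_0(Z)$, and put $m_P(\vartheta)=\mathbb E_P[p_0(Z)\rho(W,\vartheta)]$.

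The model $\mathcal P_B$ consists of all NGPs that satisfy (3) at an interior point $\theta(P)$ and for which
$$\mathbb E[\bar\rho^{\,4}\mid Z]\le B,\qquad |m_P(\vartheta_1)-m_P(\vartheta_2)|\ge|\vartheta_1-\vartheta_2|/B\quad\text{for }\vartheta_1,\vartheta_2\in\Theta.\tag{4}$$
The second condition says that a conventional pooled estimator identifies $\theta$. In linear, logit and Poisson regression with bounded, non-collinear regressors, it holds for large $B$ with the regressors as $p_0$.

#### Efficiency criterion

Let $d(P,Q)$ be the infimum of $\Pr(W_{12}\ne W_{12}^*)$ over all ways of generating networks $W\sim P$ and $W^*\sim Q$ from the same attributes and shocks. Two NGPs are thus close if editing a small fraction of dyads turns one into the other.

Let the loss $\ell\ge0$ be bounded, continuous, even, and nondecreasing on $[0,\infty)$. In the manner of Hájek (1972) and Chamberlain (1987), define the local asymptotic minimax risk at $P$ in a model $\mathcal P$ as
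$$\mathcal R(P)=\lim_{\eta\downarrow0}\ \liminf_{N\to\infty}\ \inf_{\hat\beta}\ \sup_{Q\in\mathcal P:\ d(P,Q)\le\eta}\mathbb E_Q\,\ell\big(\sqrt N(\hat\beta-\beta(Q))\big).\tag{5}$$
The infimum is over all estimators based on the whole observed network.

#### Estimator

Choose a $K\times q$ matrix of instruments $p(Z)$ whose first rows are $p_0(Z)$. Choose also an integer $2\le M\le N/4$ and a penalty $0<\lambda\le1$. Split the agents into groups $I_0,I_1,I_2$ of size $M$ and a group $I_3$ of size $N'=N-3M$.

First, let $\tilde\theta$ minimize the norm of the average of $p_0(Z_{ij})\rho(W_{ij},\vartheta)$ over dyads in $I_0$. Let $\hat G$ be the average of $p(Z_{ij})\,\partial_\theta\rho(W_{ij},\tilde\theta)$ over the same dyads.

Second, for each $i\in I_1$ compute
$$\hat r_i=\frac2M\sum_{j\in I_2}p(Z_{ij})\rho(W_{ij},\tilde\theta).$$
Let $\hat\gamma$ solve the quadratic program
$$\hat\Sigma=\min_{\gamma:\ \hat G'\gamma=c}\Big\{\frac1M\sum_{i\in I_1}(\gamma'\hat r_i)^2+\lambda|\gamma|^2\Big\}.\tag{6}$$
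If the program is infeasible, set $\hat\gamma=0$ and $\hat\Sigma=\infty$.

Third, set
$$\hat\beta=c'\tilde\theta-\binom{N'}2^{-1}\sum_{i<j\in I_3}\hat\gamma'p(Z_{ij})\rho(W_{ij},\tilde\theta).\tag{7}$$

Series instruments and penalized weighting are familiar from Newey (1990) and Carrasco and Florens (2000). Here they are applied to agent-level averages of the moments.

## 3 Efficiency bounds

#### General models

Suppose that there are no agent covariates, as in Graham, Niu and Powell (2019). Let $\mathcal F$ be any set of laws for $W_{12}$, and let $\beta$ be a real functional on $\mathcal F$.

We use the usual i.i.d. notions (van der Vaart, 1998, Chapter 25). Let $\mathcal T\subset L_0^2(F)$ be a linear space. Each $g\in\mathcal T$ is the score of a two-sided path in $\mathcal F$ through $F$ that is differentiable in quadratic mean. An *influence function* is a $\psi\in L_0^2(F)$ such that $\beta$ has derivative $\mathbb E[\psi g]$ along each of these paths. Assume that the set $\Psi$ of influence functions is nonempty.

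**Theorem 1.** *Let $\mathcal P$ consist of all NGPs whose dyad law lies in $\mathcal F$. At every $P$ with dyad law $F$,*
$$\mathcal R(P)\ge\mathbb E\,\ell\big(\Sigma(P)^{1/2}\xi\big),\qquad\text{where}\quad\Sigma(P)=\inf_{\psi\in\Psi}\Omega(\psi).$$

The i.i.d. bound is $\inf_{\Psi}\mathbb V(\psi)$. The dyadic bound minimizes a different quadratic form over the same set. In particular, statistics built from triangles, eigenvectors or estimated attributes cannot go below this infimum in the sense of (5).

#### Conditional moment restrictions

Return to (3), now with arbitrary agent covariates. Put
$$D(Z)=\mathbb E[\partial_\theta\rho\mid Z],\qquad \mathcal H=\{h\in L^2(Z;\mathbb R^q):\mathbb E[D'h]=c\}.$$
Define a bounded operator $L$ on $L_0^2(\nu)$, and its adjoint, by
$$Ls=\mathbb E\big[\rho\,\{s(A_1)+s(A_2)\}\mid Z\big],\qquad L^*h=2\,\mathbb E[h(Z)'\rho\mid A_1].$$
The function $Ls$ is the first-order change in the conditional moment when agents are reweighted in direction $s$. Note that $\Omega(h'\rho)=\|L^*h\|^2$. The bound is
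$$\Sigma(P)=\inf_{h\in\mathcal H}\|L^*h\|^2=\max_{(s,\tau):\ Ls+D\tau=0}\big\{2c'\tau-\|s\|^2\big\}.\tag{8}$$

To verify the second equality, take $h\in\mathcal H$ and a feasible $(s,\tau)$. Then $c'\tau=-\langle L^*h,s\rangle$, so $2c'\tau-\|s\|^2\le\|L^*h\|^2$. Conversely, let $-s$ be the point of least norm in the closure of $L^*\mathcal H$. Then $Ls$ is orthogonal to every $h$ with $\mathbb E[D'h]=0$, so it lies in the span of the columns of $D$. Hence, for some $\tau$,
$$Ls+D\tau=0,\qquad c'\tau=\|s\|^2=\Sigma(P).\tag{9}$$

**Theorem 2.** *Suppose that $Z_{12}$ determines $\{X_1,X_2\}$. Let $P\in\mathcal P_{B_0}$ for some $B_0<B$, and suppose that $\mathbb E[\rho\rho'\mid Z]\succeq I/B$. In the model $\mathcal P_B$,*
$$\mathcal R(P)=\mathbb E\,\ell\big(\Sigma(P)^{1/2}\xi\big),$$
*with $\Sigma(P)$ given by (8).*

An instrument $h\in\mathcal H$ attains the infimum in (8) exactly when $LL^*h=D\tau$ for some $\tau$. In terms of observables, this is the integral equation
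$$2\,\mathbb E\big[\rho_{12}\{\rho_{13}'h(Z_{13})+\rho_{23}'h(Z_{23})\}\mid Z_{12}\big]=D(Z_{12})\tau.$$
It replaces Chamberlain's pointwise equation $\mathbb E[\rho\rho'\mid Z]h=D\tau$.

By (8), the bound is positive if and only if $D\tau$ lies in the range of $L$ for some $\tau$ with $c'\tau\ne0$. That is, it is positive exactly when a change in $\beta$ can be mimicked by reweighting agents. This recalls the range conditions of van der Vaart (1991), although here failure of the condition makes the information infinite.

#### Contiguous alternatives

The following example shows why the neighborhoods in (5) are needed. Let the $A_i$ be fair random signs, and let $W_{ij}=(Y_{ij},S_{ij})$ with
$$Y_{ij}=(A_i+A_j)/2,\qquad S_{ij}=A_iA_j.$$
Let $\mathcal F$ be the set of laws on $[-1,1]^2$ with $\mathbb E[S]=0$, and let $\beta=\mathbb E[Y]$. The influence functions are $Y+aS$ for $a\in\mathbb R$. Since $\mathbb E[S\mid A_1]=0$, the bound is $\Sigma(P)=1$.

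Under $P$ we have the identity
$$4Y_{12}Y_{34}=S_{13}+S_{14}+S_{23}+S_{24}.$$
Let $Q_N$ be any sequence in the model whose sample laws are contiguous to those of $P$. With $Q_N$-probability tending to one, the identity holds on each of $\lfloor N/4\rfloor$ disjoint quadruples. These are independent, so it fails on a given quadruple with probability $o(1/N)$. Taking expectations gives $\beta(Q_N)^2=o(1/N)$.

The constant estimator $0$ therefore has error $o(N^{-1/2})$ along every contiguous sequence. The classical argument through parametric submodels yields only the trivial bound here.

## 4 Asymptotic distribution theory

Take the rows of $p$ to be the first $K$ members of a fixed sequence of functions that begins with the rows of $p_0$. We require that their squared supremum norms be summable and that their span be dense in $L^2(Z;\mathbb R^q)$ under every law of $Z$. Rescaled indicators of a countable generating algebra, multiplied by coordinate vectors, provide such a sequence. Let
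$$K\to\infty,\quad M/N\to0,\quad\lambda\to0,\quad\lambda\sqrt M\to\infty,\quad\lambda M^2/N\to\infty.\tag{10}$$
One choice is $M=\lfloor N^{3/4}\rfloor$ and $\lambda=N^{-1/4}$. There is no upper limit on $K$.

**Theorem 3.** *With these choices, the following hold for every $B$ and every $P\in\mathcal P_B$.*

*(i) $\sqrt N(\hat\beta-\beta)\overset D\to\mathcal N(0,\Sigma(P))$ and $\hat\Sigma\overset p\to\Sigma(P)$.*

*(ii) The estimator attains the bound locally uniformly:*
$$\lim_{\eta\downarrow0}\limsup_{N\to\infty}\sup_{Q\in\mathcal P_B:\ d(P,Q)\le\eta}\mathbb E_Q\,\ell\big(\sqrt N(\hat\beta-\beta(Q))\big)\le\mathbb E\,\ell\big(\Sigma(P)^{1/2}\xi\big).$$

*(iii) The Wald interval $\hat\beta\pm z_{1-\alpha/2}(\hat\Sigma/N)^{1/2}$ has asymptotic coverage at least $1-\alpha$, uniformly over $\mathcal P_B$.*

The minimized criterion (6) thus serves as the variance estimate. Part (iii) includes degenerate and nearly degenerate NGPs, where pooled estimators can have non-Gaussian limits (Menzel, 2021). At such NGPs the interval may be conservative.

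## 5 Rate of convergence analysis

When $\Sigma(P)=0$, Theorem 3 gives $\hat\beta-\beta=o_p(N^{-1/2})$. The attainable rate then depends on a trade-off. An instrument that nearly cancels the agent-level variation may be large, and so amplify the dyad-level variation. Define
$$v_N(P)=\min_{h\in\mathcal H}\Big\{\frac{\|L^*h\|^2}{N}+\frac{\|h\|^2}{N^2}\Big\}.\tag{11}$$
The sequence $Nv_N(P)$ decreases to $\Sigma(P)$. By weak compactness, $v_N(P)\asymp N^{-2}$ exactly when some $h\in\mathcal H$ has $L^*h=0$. In the remaining cases $v_N(P)$ lies strictly between these orders.

In this section $Z$ takes values in $[0,1]^k$ and need not determine the agent covariates. Let $\mathcal Q_B$ consist of the NGPs in $\mathcal P_B$ for which $\bar\rho^{\,4}\le B$ almost surely and, in some representation (1), $Z$ has a conditional density $f_{Z|AA}\le B$ given $(A_1,A_2)$. Graham, Niu and Powell (2019) impose a density bound of the same kind.

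Let $\phi_1,\phi_2,\dots$ be an orthonormal basis of $L^2[0,1]^k$ with $\sum_{j\le J}\phi_j^2\le CJ$. Write $\mathsf P_J$ for projection on the first $J$ members. In (6) and (7), let $p$ stack $p_0$ and $\phi_jI_q$ for $j\le N/\log N$, and take
$$M=\lfloor N/4\rfloor,\qquad\lambda=1/M.$$

We use two further conditions at $P$. The first says that dyads have some noise of their own:
$$\mathbb E[\tilde\rho\tilde\rho'\mid Z]\succeq I/B,\qquad\text{where }\tilde\rho=\rho-\mathbb E[\rho\mid A_1,A_2,Z].\tag{12}$$
For the second, put $e_a(z)=\mathbb E[\rho\mid A_1=a,Z=z]\,f_{Z|A}(z|a)$. We require, for some $\iota>0$,
$$\mathbb E\int|e_{A_1}-\mathsf P_Je_{A_1}|^2dz+\int|Df_Z-\mathsf P_J(Df_Z)|^2dz=O(J^{-1-\iota}).\tag{13}$$
With a suitable wavelet basis, mean-square Sobolev smoothness greater than $k/2$ is sufficient.

**Theorem 4.** *Fix $\alpha\in(0,1/3)$. Let $P\in\mathcal Q_{B_0}$ for some $B_0<B$, with $f_Z\ge1/B$.*

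*(i) Suppose that (12) holds. There is $\underline C_\alpha>0$ such that, for large $N$, every interval with coverage at least $1-\alpha$ throughout $\mathcal Q_B$ has length at least $\underline C_\alpha v_N(P)^{1/2}$ with $P$-probability at least $1-3\alpha$.*

*(ii) There is $\bar C_\alpha$, not depending on $P$ or on $N\ge8$, such that $\hat\beta\pm\bar C_\alpha(\hat\Sigma/N)^{1/2}$ has coverage at least $1-\alpha$ throughout $\mathcal Q_B$. If (13) holds, its length and $|\hat\beta-\beta|$ are both $O_p(v_N(P)^{1/2})$ under $P$.*

The interval in (i) may be designed with $P$ in mind. The single interval in (ii) matches it, with no logarithmic loss. Benchmarks of this kind for a single distribution follow Low (1997) and Cai, Low and Xia (2013). The duality used in the proof of (i) is in the spirit of Donoho and Liu (1991).

## 6 Examples

#### Gravity

Consider an undirected version of the model in Graham (2020):
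$$Y_{ij}=\mu_{ij}U_iU_jV_{ij},\qquad\mu_{ij}=\exp(R_{ij}'\theta),\qquad R_{ij}=(1,\ S_i+S_j,\ T_{ij})'.$$
Size $S_i$ and distance $T_{ij}$ are bounded functions of the covariates, and $Z_{ij}=\{X_i,X_j\}$. The variables $U_i$ and $V_{ij}$ are independent of each other and of the covariates. They have mean one and finite fourth moments, and $\mathbb V(U_i)=\sigma_U^2>0$. The researcher assumes only that $\mathbb E[Y_{ij}\mid Z_{ij}]=\mu_{ij}$.

Here $D=-\mu R'$ and
$$Ls=\mu\{a(X_1)+a(X_2)\},\qquad a(x)=\mathbb E[(U_1-1)s(A_1)\mid X_1=x].$$
For given $a$, the least value of $\|s\|^2$ is $\mathbb E[a^2]/\sigma_U^2$. Suppose that size is not constant and that distance is not an additive function of $X_1$ and $X_2$. Then $Ls+D\tau=0$ forces $\tau_3=0$ and $a=\tau_1/2+\tau_2S$. By (8),
$$\Sigma_{\rm size}=\sigma_U^2/\mathbb V(S_1),\qquad\Sigma_{\rm distance}=0.$$

Poisson pseudo-likelihood uses an instrument $h=R'b$ with $b\ne0$, for which $L^*h=2(U_1-1)\mathbb E[\mu R\mid X_1]'b$. Its distance coefficient therefore has positive limiting variance whenever the components of $\mathbb E[\mu R\mid X_1]$ are linearly independent. The same holds for Chamberlain's instrument $R'b/\mu$, with $\mathbb E[R\mid X_1]$ in place of $\mathbb E[\mu R\mid X_1]$. Both then have asymptotic relative efficiency zero. Unlike a fixed-effects estimator, (7) obtains its improvement without assuming that the agent effects are multiplicative.

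#### Intermediate rates

Let $Z_{ij}$ be uniform on $[0,1]$, let $\phi_l(z)=\sqrt2\cos(\pi lz)$, and let
$$Y_{ij}=\theta R(Z_{ij})+U_i(Z_{ij})+U_j(Z_{ij})+\varepsilon_{ij},$$
$$R=\sum_{l\ge1}l^{-b}\phi_l,\qquad U_i=\sum_{l\ge1}l^{-a}A_{il}\phi_l.$$
Here $a,b>1$, the $A_{il}$ and $\varepsilon_{ij}$ are fair signs, and all these random inputs are independent. The conditions of Theorem 4 hold with the cosine basis, and
$$v_N^{-1}=\sum_{l\ge1}\frac{l^{-2b}}{4l^{-2a}/N+1/N^2}.$$
Splitting the sum at $l=N^{1/(2a)}$ gives the following rates.

| Case | Optimal rate $v_N^{-1/2}$ |
|---|---|
| $b>a+1/2$ | $\sqrt N$ |
| $b=a+1/2$ | $\sqrt{N\log N}$ |
| $b<a+1/2$ | $N^{1-(2b-1)/(4a)}$ |

Every exponent in $(1/2,1)$ appears in the last row. Least squares converges at rate $\sqrt N$ in all three cases.

## 7 Extensions

The lower bound argument also covers the density $f_W(w)$ at a point, which has no i.i.d. influence function. In the model of Graham, Niu and Powell (2019), reweighting agents leaves the bounded conditional density $f_{W|AA}$ unchanged, so no balancing is needed. Lemma 1 below applies directly with $s=2\{f_{W|A}(w|\cdot)-f_W(w)\}$. It gives the lower bound $4\mathbb V(f_{W|A}(w|A_1))$, which is the limiting variance of their kernel estimator.

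Directed data are covered when $X_1\ne X_2$ almost surely. Fix an ordering of the covariate space, and let $W_{ij}$ list the two directed outcomes in the order determined by $X_i$ and $X_j$. Then (1) holds, and $\rho$ has one component for each direction.

Some questions remain open. Theorem 1 is a lower bound, and we prove attainment only for conditional moment restrictions. Theorem 4 does not give sharp constants, and it uses different tuning from Theorem 3. Its density condition also excludes conditioning on continuous agent covariates. For such covariates and bounded $\bar\rho$, the proof of part (ii) still applies with the instruments of Section 4. It gives a valid interval whose squared length is
$$O_p\Big(\min_{\gamma:\ p'\gamma\in\mathcal H}\big\{\|L^*p'\gamma\|^2/N+|\gamma|^2/N^2\big\}\Big),$$
but we do not claim a matching lower bound.

## A Proofs

#### Reduction to reweighting of agents

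Let $s\in L_0^2(\nu)$ have $\|s\|^2=\Sigma>0$. Let $s_N$ be $s\,1\{|s|\le N^{1/8}\}$ minus its mean, so that $s_N\to s$ in $L^2$. For fixed $t$ and large $N$, define
$$d\nu_t=(1+ts_N/\sqrt N)\,d\nu.$$

**Lemma 1.** *Suppose that for every finite $\mathbb T\subset\mathbb R$ containing $0$, every $\eta>0$ and all large $N$, there are $Q_t\in\mathcal P$, $t\in\mathbb T$, such that:*

*(a) $d(P,Q_t)\le\eta$;*

*(b) $|\sqrt N(\beta(Q_t)-\beta(P))-t\Sigma|\le\eta$;*

*(c) a randomization not depending on $t$ turns $N$ independent draws from $\nu_t$ into a network whose law is within total variation $\eta$ of the sample law under $Q_t$.*

*Then $\mathcal R(P)\ge\mathbb E\,\ell(\Sigma^{1/2}\xi)$.*

*Proof.* Fix a prior $(w_t)$ on $\mathbb T$. By (c), any estimator of $\beta$ yields a randomized estimator of $t\Sigma$ based on $N$ draws from $\nu_t$. The loss is bounded and uniformly continuous. By (b) and (c), the two risks therefore differ by an amount that vanishes with $\eta$, uniformly over estimators.

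The Bayes risk in the i.i.d. problem is
$$\mathbb E_0\inf_y\sum_tw_t\,\mathrm{LR}_t\,\ell(y-t\Sigma),$$
where the likelihood ratios satisfy
$$\log\mathrm{LR}_t=\frac t{\sqrt N}\sum_is(A_i)-\frac{t^2\Sigma}2+o_p(1).$$
The infimum is a nonnegative continuous function of $(\mathrm{LR}_t)_{t\in\mathbb T}$. The lower limit of the Bayes risk is therefore at least the Bayes risk for estimating $t\Sigma$ from one $\mathcal N(t\Sigma,\Sigma)$ observation.

By (a), we may let $\eta\downarrow0$ and conclude that $\mathcal R(P)$ is at least this Gaussian Bayes risk. Finite priors approximating increasingly diffuse normal priors bring it arbitrarily close to $\mathbb E\,\ell(\Sigma^{1/2}\xi)$, by Anderson's lemma. ∎

Write $\Pi s=\mathbb E[s(A_1)+s(A_2)\mid W_{12}]$. The adjoint of $\Pi$ on $L_0^2(F)$ is $\Pi^*\psi=2\mathbb E[\psi\mid A_1]$. If agents are drawn from $\nu_t$ and (1) is otherwise unchanged, the dyad law has $F$-density
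$$f_t^\circ=1+t\,\Pi s_N/\sqrt N+O(N^{-3/4}).\tag{14}$$
The remainder is uniform, and $f_t^\circ\to1$ uniformly.

In the next two proofs we may assume that $\Sigma(P)>0$, since otherwise the lower bound is trivial. We fix $\mathbb T$, then a small $\epsilon>0$, and then let $N\to\infty$. Each agent is independently designated a *balancing agent* with probability $\epsilon$. A dyad with one balancing agent is *owned* by that agent. If it has two, a fair coin selects the owner. A dyad is owned with probability
$$\delta=1-(1-\epsilon)^2\in[\epsilon,2\epsilon],$$
and each endpoint is the owner with probability $\delta/2$.

#### Demonstration of Theorem 1

*Choice of direction.* Fix $\psi_0\in\Psi$, so that $\Psi=\psi_0+\mathcal T^\perp$. Let $s$ be the projection of $\Pi^*\psi_0$ on $(\Pi^*\mathcal T^\perp)^\perp$. Then
$$\|s\|^2=\Sigma(P),\qquad\mathbb E[\psi_0\Pi s]=\Sigma(P),\qquad\Pi s\in\overline{\mathcal T}.$$
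Choose $g\in\mathcal T$ with $\|g-\Pi s\|\le\epsilon$. Let $F_t$ be the point at $t/\sqrt N$ on its path. We construct an NGP whose dyad law is exactly $F_t$.

*Removal of a negligible set.* Let $f_t$ be the density of the part of $F_t$ that is absolutely continuous with respect to $F$. Differentiability in quadratic mean gives $\sqrt N(\sqrt{f_t}-1)\to tg/2$ in $L^2(F)$, and the singular part has mass $o(1/N)$.

Let $\mathbb B$ be the union over $t\in\mathbb T$ of the sets $\{|f_t-1|>\delta/4\}$ and of $F$-null sets carrying the singular parts. Then $F(\mathbb B)\to0$. By uniform integrability,
$$N\int_{\mathbb B}(\sqrt{f_t}-1)^2dF\to0\qquad\text{for each }t.$$
On $\mathbb B$, the sum $\sum_t(\sqrt{f_t}-1)^2$ is almost surely bounded away from zero, so $F(\mathbb B)=o(1/N)$. The inequality $f_t\le2+2(\sqrt{f_t}-1)^2$ then gives $F_t(\mathbb B)=o(1/N)$. Since $f_t$ is bounded off $\mathbb B$,
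$$\sqrt N(f_t-1)1_{\mathbb B^c}\to tg\quad\text{in }L^2(F).\tag{15}$$

*Construction.* Draw all attributes from $\nu_t$. Generate unowned dyads by (1), but replace any outcome in $\mathbb B$ by an independent draw from $F(\cdot\mid\mathbb B^c)$. Call the resulting law $F_t^\bullet$ and its density $f_t^\bullet$. Off $\mathbb B$ we have $f_t^\bullet=f_t^\circ+o(1/N)$ uniformly. By (14),
$$\sqrt N(f_t^\bullet-1)1_{\mathbb B^c}\to t\,\Pi s\quad\text{in }L^2(F).\tag{16}$$

Define
$$\Lambda_t=\{F_t-(1-\delta)F_t^\bullet\}/\delta.$$
Off $\mathbb B$, its density $l_t$ is at least $3/4-o(1)$. On $\mathbb B$ it equals $F_t/\delta$. Hence $\Lambda_t$ is a probability measure for large $N$.

Give each balancing agent an independent label drawn from $\Lambda_t$, and set every dyad it owns equal to that label. This defines an NGP $Q_t$ with dyad law $(1-\delta)F_t^\bullet+\delta\Lambda_t=F_t$. Thus $Q_t\in\mathcal P$.

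*Conditions of Lemma 1.* A maximal coupling of $\nu$ and $\nu_t$ gives $d(P,Q_t)\le\delta+o(1)$. Also, $\sqrt N(\beta(Q_t)-\beta(P))\to t\,\mathbb E[\psi_0g]$, which is within $|t|\,\|\psi_0\|\epsilon$ of $t\Sigma(P)$.

For (c), use the same construction with labels drawn from $\Lambda_0$. Given the attributes, this does not depend on $t$. By (15) and (16),
$$\begin{aligned}N\int(\sqrt{d\Lambda_t}-\sqrt{d\Lambda_0})^2&\le N\int_{\mathbb B^c}(l_t-l_0)^2dF+o(1)\\&=t^2\delta^{-2}\|g-(1-\delta)\Pi s\|^2+o(1)\\&\le t^2(1+\|\Pi s\|)^2+o(1).\end{aligned}$$
The limiting bound does not depend on $\epsilon$, and an agent carries a label only with probability $\epsilon$. Squared Hellinger distance is subadditive over independent agents. The total variation error in (c) is therefore at most $|t|(1+\|\Pi s\|)\sqrt\epsilon+o(1)$. Taking $\epsilon$ small verifies all three conditions. ∎

#### Demonstration of Theorem 2

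The upper bound is Theorem 3(ii), proved below. For the lower bound, a balancing agent can no longer set all its dyads equal to one label, because each dyad must agree with the partner's covariates. We use random signs instead. Constants in this proof may depend on $P$ and $\mathbb T$, but not on $\epsilon$ or $N$.

*The error to be corrected.* Take $(s,\tau)$ from (9). Put $\theta_t=\theta+t\tau/\sqrt N$ and $\rho_t=\rho(W,\theta_t)$, and define
$$\mu_t=\mathbb E[\rho_t\mid Z],\qquad e_t=\mathbb E[\rho_tf_t^\circ\mid Z].$$
Taylor's theorem, (4), (9) and (14) give, uniformly in $Z$,
$$\sqrt N|\mu_t|\le C,\qquad\sqrt Ne_t=tL(s_N-s)+O(N^{-1/4}).\tag{17}$$

The function $\kappa=|L(s_N-s)|$ is small in mean square but need not be uniformly small. Balancing agents will therefore favor values of $Z$ at which it is large. Define
$$\pi(Z)=\frac{1+\kappa/\epsilon}{\mathbb E[1+\kappa/\epsilon\mid X_1,X_2]},\qquad\omega_i=1+\frac1\epsilon\,\mathbb E\big[(s_N-s)^2(A_i)\mid X_i\big]^{1/2}.$$
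Then $\omega_i\to1$ in $L^2$. Since $Z$ determines $\{X_1,X_2\}$, the Cauchy–Schwarz inequality gives $\mathbb E[1+\kappa/\epsilon\mid X_1,X_2]\le C(\omega_1+\omega_2)$. For large $N$, (17) then yields
$$\sqrt N|e_t|\le C(\kappa+\epsilon)\le C\epsilon\,\pi\,(\omega_1+\omega_2).\tag{18}$$

Let $j_t=\mathbb E[f_t^\circ\mid X_1,X_2]$. This is the density of the covariate pair after reweighting, and it tends to one uniformly. By (17) and (18), the function
$$y_t(Z)=\frac{\sqrt N\{(1-\delta)e_t+\delta j_t\pi\mu_t\}}{\delta j_t\pi\,(\omega_1+\omega_2)}$$
is bounded by $C$.

Let $\zeta$ be $\rho\,1\{|\rho|\le2B\}$ minus its conditional mean given $Z$. By (4) and the variance assumption, $\mathbb E[\rho\zeta'\mid Z]\succeq3I/(4B)$. Hence $\Gamma_t=\mathbb E[\rho_t\zeta'\mid Z]$ has a uniformly bounded inverse for large $N$. The functions $\chi_t=-\zeta'\Gamma_t^{-1}y_t$ satisfy
$$\mathbb E[\chi_t\mid Z]=0,\qquad\mathbb E[\rho_t\chi_t\mid Z]=-y_t,\qquad\sum_{t\in\mathbb T}|\chi_t|\le C_1,\tag{19}$$
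where $C_1>0$ does not depend on $\epsilon$.

Finally, call agent $i$ *exceptional* if $\omega_i>a_N\sqrt N$. Because $\omega_i\to1$ in $L^2$, we can let $a_N\to0$ so slowly that this event has probability $o(1/N)$ under every $\nu_t$.

*Construction.* Under $Q_t$, draw all attributes from $\nu_t$. Give each balancing agent conditionally independent signs $(S_{iu})_{u\in\mathbb T}$. All are fair, except that $S_{it}$ has conditional mean $2C_1\omega_i/\sqrt N$ when $i$ is not exceptional. Generate the dyads independently given the agents, as follows.

- If either endpoint is exceptional, use density $1-\zeta'\Gamma_t^{-1}\mu_t$ relative to $F(\cdot\mid X_i,X_j)$.
- Otherwise, if the dyad is unowned, use (1).
- Otherwise, if $i$ is the owner, use density $\pi\{1+\sum_uS_{iu}\chi_u/C_1\}$ relative to $F(\cdot\mid X_i,X_j)$.

By (17) and (19), these are probability densities for large $N$.

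*The model holds exactly.* On pairs with no exceptional endpoint, the dyad law of $Q_t$ has $F$-density
$$(1-\delta)f_t^\circ+\delta j_t\pi\big\{1+(\omega_1+\omega_2)\chi_t/\sqrt N\big\}.\tag{20}$$
Multiplying by $\rho_t$ and taking the expectation given $Z$ yields zero, by (19) and the definition of $y_t$. On the other pairs the density is $j_t(1-\zeta'\Gamma_t^{-1}\mu_t)$, and the same operation yields $j_t(\mu_t-\mu_t)=0$. Since $Z$ determines which case applies, (3) holds under $Q_t$ at $\theta_t$.

The density is uniformly of the form $(1+o(1))\pi^*(Z)$. Here $\pi^*=1-\delta+\delta\pi$ in the first case and $\pi^*=1$ in the second. Hence $\mathbb E_{Q_t}[\bar\rho^{\,4}\mid Z]\le(1+o(1))B_0$. Moreover $\mathbb E|\pi^*-1|\le2\delta$, so $m_{Q_t}-m_P$ has Lipschitz constant at most $C\epsilon+o(1)$. Thus $Q_t\in\mathcal P_B$ for small $\epsilon$ and large $N$.

*Conditions of Lemma 1.* As before, $d(P,Q_t)\le\delta+o(1)$. Condition (b) holds with zero error, by (9).

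For (c), make all signs fair and use the $t=0$ rule on exceptional pairs. An exceptional agent appears in the sample with probability $o(1)$. The Kullback–Leibler divergence due to the biased signs is at most
$$N\epsilon\cdot4C_1^2\,\mathbb E_{\nu_t}[\omega_1^2]/N=4C_1^2\epsilon+o(1).$$
Pinsker's inequality and a small choice of $\epsilon$ complete the proof. ∎

#### Expansion of the estimator

Put $G=\mathbb E[pD]$ and $r(A_1)=2\mathbb E[p\rho\mid A_1]$, and write $r_i=r(A_i)$. By (4), the least singular value of $G$ is at least $1/B$. The instruments of Sections 4 and 5 both satisfy
$$\mathbb E[pp'\mid A_1,A_2]\preceq CI,\qquad\sup|p|^2\le CM/\log M.\tag{21}$$
It follows that, for any random $q$-vector $y$ and any fixed $\gamma$,
$$\big|\mathbb E[py\mid A_1,A_2]\big|^2\le C\,\mathbb E[|y|^2\mid A_1,A_2],\qquad\mathbb E[|p'\gamma|^2\bar\rho^{\,2}]\le C|\gamma|^2.\tag{22}$$
In particular, $\mathbb E|r_1|^4\le C$.

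We also use the projection decomposition of Graham, Niu and Powell (2019). The centered average of a vector $y(W_{ij})$ over the dyads of $m$ agents equals
$$\frac2m\sum_i\big(\mathbb E[y\mid A_i]-\mathbb E[y]\big)+R_m,\qquad\mathbb E|R_m|^2\le\binom m2^{-1}\mathbb E|y|^2.\tag{23}$$

**Lemma 2.** *The following bounds hold uniformly in $N$, $M$, $K$, $\lambda$ and $P\in\mathcal P_B$, subject to (21).*

*(a) $\mathbb E|\tilde\theta-\theta|^2\le C/M$ and $|\hat G-G|_{\rm op}=O_p(M^{-1/2})$.*

*(b) When (6) is feasible,*
$$\hat\beta-\beta=-\frac1{N'}\sum_{i\in I_3}\hat\gamma'r_i+|\hat\gamma|\,O_p(M^{-1}).$$

*(c) For nonrandom $\gamma$, $\mathbb E[\{\gamma'(\hat r_i-r_i)\}^2]\le C|\gamma|^2/M$. Also, $\mathbb E|\hat r_i-r_i|^2\le C\sup|p|^2/M$.*

*(d) For nonrandom $\gamma$, on the event $|\hat G-G|_{\rm op}\le1/(2B)$,*
$$\hat\Sigma^{1/2}\le\Big\{\frac1M\sum_{i\in I_1}(\gamma'r_i)^2+\lambda|\gamma|^2\Big\}^{1/2}+O_p\big(|G'\gamma-c|+|\gamma|M^{-1/2}\big).$$

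*Proof.* (a) Let $\hat m$ be the first-step average. By (4), $|\tilde\theta-\theta|\le2B\sup_\Theta|\hat m-m_P|$. An average over all dyads is an average, over permutations, of averages over $\lfloor M/2\rfloor$ disjoint dyads (Hoeffding, 1963). Disjoint dyads are independent. The summands are Lipschitz in a compact finite-dimensional parameter, with square-integrable envelope and Lipschitz constant. Jensen's inequality and the i.i.d. maximal inequality for such classes (van der Vaart and Wellner, 1996, Theorem 2.14.1) give $\mathbb E\sup_\Theta|\hat m-m_P|^2\le C/M$.

Let $\hat G_0$ be $\hat G$ evaluated at $\theta$. By (21)–(23), $\mathbb E|\hat G_0-G|^2\le C/M$. Writing $\hat{\mathbb E}$ for the average over dyads in $I_0$,
$$|\hat G-\hat G_0|_{\rm op}\le|\tilde\theta-\theta|\,\big|\hat{\mathbb E}[pp']\big|_{\rm op}^{1/2}\,\hat{\mathbb E}[\bar\rho^{\,2}]^{1/2}.$$
By (21), $|\mathbb E[pp'\mid A_1]|^2\le CM$ and $|pp'|^2\le CM^2$. Then (23) gives $\mathbb E|\hat{\mathbb E}[pp']-\mathbb E[pp']|^2\le C$. The last two factors in the display are therefore $O_p(1)$.

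(b) Condition on the data for $I_0\cup I_1\cup I_2$. By Taylor's theorem, (22), part (a) and the constraint $\hat G'\hat\gamma=c$, each summand in (7) has mean
$$\hat\gamma'G(\tilde\theta-\theta)+O(|\hat\gamma||\tilde\theta-\theta|^2)=c'(\tilde\theta-\theta)+|\hat\gamma|\,O_p(M^{-1}).$$
Apply (23) to the centered average. Its remainder has conditional mean square at most $C|\hat\gamma|^2/N^2$. Replacing $\tilde\theta$ by $\theta$ in its leading term adds an error with conditional mean square at most $C|\hat\gamma|^2|\tilde\theta-\theta|^2/N$. Both errors are $|\hat\gamma|\,O_p(M^{-1})$.

(c) Given $A_i$ and the data for $I_0$, the vector $\hat r_i$ is an average of $M$ i.i.d. terms. Separating variance and squared bias, and using (22), gives
$$\mathbb E[\{\gamma'(\hat r_i-r_i)\}^2]\le C|\gamma|^2\big(M^{-1}+\mathbb E|\tilde\theta-\theta|^2\big).$$
The same calculation for the whole vector has $\sup|p|^2$ in place of $|\gamma|^2$.

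(d) The vector $\gamma^*=\gamma+\hat G(\hat G'\hat G)^{-1}(c-\hat G'\gamma)$ is feasible. By (a), $|\gamma^*-\gamma|$ has the order of the stated remainder. The square root of the criterion in (6) is a norm. Since $\mathbb E|\hat r_i|^2\le C$, this norm is at most $O_p(1)$ times the Euclidean norm. The triangle inequality and (c) finish the proof. ∎

#### Demonstration of Theorem 3

*The studentized statistic.* Consider any sequence $P_N\in\mathcal P_B$. Program (6) is feasible with probability tending to one. Here $\sup|p|\le C$, so Lemma 2(c) and the bound $\mathbb E|r_1|^4\le C$ give
$$\Big|\frac1M\sum_{i\in I_1}\hat r_i\hat r_i'-\mathbb E[r_1r_1']\Big|=O_p(M^{-1/2})=o_p(\lambda).$$
The penalty therefore dominates the estimation error. With probability tending to one,
$$\hat\gamma'\mathbb E[r_1r_1']\hat\gamma\le\hat\Sigma.\tag{24}$$

Put $\bar\gamma=\hat\gamma/\hat\Sigma^{1/2}$, so that $|\bar\gamma|^2\le1/\lambda$. By Lemma 2(b) and (10),
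$$T_N\equiv\frac{\sqrt N(\hat\beta-\beta(P_N))}{\hat\Sigma^{1/2}}=-\frac{\sqrt N}{N'}\sum_{i\in I_3}\bar\gamma'r_i+o_p(1).$$
Condition on the first three groups, on the event (24). The summands are i.i.d. with mean zero and variance $\sigma_N^2\le1$. By Cauchy–Schwarz, their third absolute moment is at most $C|\bar\gamma|^2\le C/\lambda=o(\sqrt N)$.

Lindeberg's replacement argument shows that the bounded Lipschitz distance between the conditional law of the leading term and $\mathcal N(0,\sigma_N^2)$ tends to zero. Thus $T_N$ is tight, and every subsequential limit has the form $\sigma\xi$, with $\sigma\in[0,1]$ independent of $\xi$. This proves (iii).

*Local uniformity.* Suppose now that $d(P_N,P)\to0$. The law of $(W_{12},W_{13})$ then converges in total variation. By (4), $\theta(P_N)\to\theta(P)$. For any fixed $\gamma$ with finitely many nonzero entries, (2) and the fourth-moment bound show that $G'\gamma$ and $\mathbb E[(\gamma'r_1)^2]$ converge to their values under $P$.

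Fix $\eta>0$. Approximate a nearly optimal $h\in\mathcal H$ by finitely many instruments, and adjust the coefficients on $p_0$ to restore the constraint. This gives a fixed $\gamma$ with $G'\gamma=c$ and $\mathbb E[(\gamma'r_1)^2]<\Sigma(P)+\eta$ under $P$. Lemma 2(d) then yields
$$\Pr\nolimits_{P_N}\{\hat\Sigma\le\Sigma(P)+\eta\}\to1.\tag{25}$$
On this event, $\sqrt N|\hat\beta-\beta(P_N)|\le(\Sigma(P)+\eta)^{1/2}|T_N|$. The upper limit of the risk is therefore at most $\mathbb E\,\ell((\Sigma(P)+\eta)^{1/2}\xi)$. Since $\eta$ and the sequence are arbitrary, (ii) follows.

*Fixed $P$.* If $\Sigma(P)=0$, part (i) follows from (25) and tightness of $T_N$. Otherwise take $(s,\tau)$ from (9). Lemma 2(a) and (25) give $G'\hat\gamma=c+O_p((\lambda M)^{-1/2})$. Hence
$$\hat\gamma'\mathbb E[r_1r_1']\hat\gamma=\|L^*p'\hat\gamma\|^2\ge2\tau'G'\hat\gamma-\|s\|^2=\Sigma(P)+o_p(1).$$
Together with (24) and (25), this gives $\hat\Sigma\overset p\to\Sigma(P)$ and $\sigma_N\overset p\to1$, proving (i). ∎

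#### Demonstration of Theorem 4(i)

Let $h$ solve (11). Its first-order condition is $LL^*h/N+h/N^2=D\tau_0$ for some $\tau_0$. Taking the inner product with $h$ gives $c'\tau_0=v_N$. For a small constant $\eta>0$, put
$$s=-\frac{\eta L^*h}{N\sqrt{v_N}},\qquad\tau=\frac{\eta\tau_0}{\sqrt{v_N}}.$$
Since $\|L^*h\|^2\le Nv_N$ and $\|h\|^2\le N^2v_N$,
$$c'\tau=\eta\sqrt{v_N},\qquad\|s\|\le\eta/\sqrt N,\qquad\|Ls+D\tau\|\le\eta/N.$$
By (4), $|\tau|\le C\|D\tau\|\le C\eta/\sqrt N$. The density bounds give $\sup|L^*h|\le C\|h\|$, so $\sup|s|\le C\eta$.

Write $s_i=s(A_i)$, and define
$$e=\mathbb E[\rho(W,\theta+\tau)(1+s_1)(1+s_2)\mid Z].$$
Then $\sup|e|\le C\eta$, and Taylor's theorem gives
$$\|e\|\le\|Ls+D\tau\|+C(|\tau|+\|s\|)^2\le C\eta/N.$$

By (12), $\Gamma=\mathbb E[\rho(W,\theta+\tau)\tilde\rho'\mid Z]$ has a uniformly bounded inverse for large $N$. Set
$$b=-\frac{\tilde\rho'\Gamma^{-1}e}{(1+s_1)(1+s_2)}.$$
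This function has mean zero given $(A_1,A_2,Z)$. For small $\eta$, both $|s|$ and $|b|$ are at most $1/2$. Define $Q$ by multiplying the law of each attribute by $1+s$, and the conditional law of each dyad given its attributes by $1+b$.

The density of $(A_1,A_2,W)$ under $Q$ relative to $P$ is $(1+s_1)(1+s_2)-\tilde\rho'\Gamma^{-1}e$. Hence (3) holds exactly at $\theta+\tau$. The bound on $\bar\rho$ and the density $f_{Z|AA}$ are unchanged. The relative density tends to one in $L^1$, so (4) holds for large $N$. Thus $Q\in\mathcal Q_B$.

Even with the attributes observed, the Kullback–Leibler divergence between the two sample laws is at most
$$N\|s\|^2+n\,\mathbb E[(1+s_1)(1+s_2)b^2]\le C\eta^2.$$
Choose $\eta$ so that their total variation distance is at most $\alpha$. Any interval valid on $\mathcal Q_B$ then contains both $\beta(P)$ and $\beta(Q)$ with $P$-probability at least $1-3\alpha$. These values differ by $\eta\sqrt{v_N}$. ∎

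#### Demonstration of Theorem 4(ii)

The penalty $\lambda=1/M$ is too small for the argument leading to (24). We use instead a leave-one-out argument of the kind developed for least squares by Forster and Warmuth (2002) and Mourtada and Rosasco (2022). If (6) is infeasible, the interval is the whole line. We therefore work on the event of feasibility, which depends only on the data for $I_0$.

*Adding one agent.* Introduce an independent agent $0$, and compute $\hat r_0$ from its dyads with $I_2$. Given the data for $I_0$ and the attributes of $I_2$, the vectors $\hat r_i$, $i\in I_1\cup\{0\}$, are i.i.d. Put
$$\mathcal S(\gamma)=\sum_{i\in I_1}(\gamma'\hat r_i)^2+|\gamma|^2,\qquad S=\mathcal S(\hat\gamma)=M\hat\Sigma.$$
Let $\gamma_+$ minimize $\mathcal S(\gamma)+(\gamma'\hat r_0)^2$ under the same constraint, and let $S_+$ be the minimum.

Put $\Delta=\hat\gamma-\gamma_+$. Subtracting the two first-order conditions in direction $\Delta$ gives
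$$|\Delta|^2\le\mathcal S(\Delta)=(\gamma_+'\hat r_0)(\Delta'\hat r_0).$$
It follows that $|\hat\gamma'\hat r_0|\le(1+|\hat r_0|^2)|\gamma_+'\hat r_0|$. Also $S_+\le S+(\hat\gamma'\hat r_0)^2\le(1+|\hat r_0|^2)S$. Therefore
$$\frac{(\hat\gamma'\hat r_0)^2}S\le\min\Big\{|\hat r_0|^2,\ (1+|\hat r_0|^2)^3\,\frac{(\gamma_+'\hat r_0)^2}{S_+}\Big\}.\tag{26}$$
The $M+1$ ratios $(\gamma_+'\hat r_i)^2/S_+$ are exchangeable and sum to at most one. Each has expectation at most $1/(M+1)$.

*Size of the added vector.* Given $A_0$ and the data for $I_0$, the vector $\hat r_0$ averages $M$ i.i.d. vectors of norm at most $C(M/\log M)^{1/2}$. By (22) their mean has norm at most $C$, so $|\hat r_0|$ has conditional expectation at most $C$. Changing one summand changes $|\hat r_0|$ by at most $C(M\log M)^{-1/2}$.

The bounded differences inequality now gives a constant $C_2$ with $\Pr(|\hat r_0|^2>C_2)\le M^{-2}$. We also have $|\hat r_0|^2\le CM$ almost surely. Using the two bounds in (26) on the corresponding events,
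$$\mathbb E\big[(\hat\gamma'\hat r_0)^2/\hat\Sigma\big]\le(1+C_2)^3+C.\tag{27}$$

*Coverage.* Let $\mathcal G$ be generated by all attributes and shocks within $I_0\cup I_1\cup I_2$. Put $\bar r(a)=\mathbb E[\hat r_0\mid\mathcal G,A_0=a]$. Given $a$ and $\tilde\theta$, this is an average of i.i.d. functions of the $A_j$, $j\in I_2$. By (22), these functions are bounded by $C$, and their mean is within $C|\tilde\theta-\theta|$ of $r(a)$. Hence $\mathbb E\int|\bar r-r|^2d\nu\le C/M$.

Jensen's inequality and $|\hat\gamma|^2\le M\hat\Sigma$ give
$$\frac{\hat\gamma'\mathbb E[r_1r_1']\hat\gamma}{\hat\Sigma}\le2\,\mathbb E\Big[\frac{(\hat\gamma'\hat r_0)^2}{\hat\Sigma}\,\Big|\,\mathcal G\Big]+2M\int|\bar r-r|^2d\nu.$$
By (27), the right side has expectation at most $C$. Lemma 2(b) and the conditional Chebyshev inequality show that $|\hat\beta-\beta|/(\hat\Sigma/N)^{1/2}$ is bounded in probability, uniformly over $N\ge8$ and $\mathcal Q_B$. This supplies $\bar C_\alpha$.

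*Length.* Let $h$ solve (11), and let $J=\lfloor N/\log N\rfloor$. Let $\gamma$ contain the coefficients of $\mathsf P_Jh$, with zeros for the rows of $p_0$. Since $f_Z\ge1/B$, we have $\int|h|^2dz\le B\|h\|^2$ and hence $|\gamma|\le C\|h\|$. Note that
$$L^*h(a)=2\int h'e_a\,dz,\qquad\mathbb E[D'h]=\int f_ZD'h\,dz.$$
Condition (13) and the Cauchy–Schwarz inequality therefore give
$$\|L^*(h-\mathsf P_Jh)\|+|G'\gamma-c|\le C\|h\|/\sqrt N.$$
By Lemma 2(d) and Markov's inequality,
$$\hat\Sigma^{1/2}=O_p\big(\|L^*h\|+\|h\|/\sqrt N\big)=O_p\big(\sqrt{Nv_N(P)}\big).$$
This bounds the length of the interval and, by the preceding step, the estimation error. ∎
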